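\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newcounter{stepcount}[section]
\newcommand{\step}[1]{\stepcounter{stepcount}\smallskip\noindent\textbf{Step \arabic{stepcount}:} #1\par}

\title[Steady Three-Dimensional Prandtl Layers]{Global Existence for Steady Three-Dimensional Prandtl Layers with Secondary Flow over a Moving Wall}
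\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Global weak solutions are constructed for the steady three-dimensional Prandtl equations between a uniform stream and a wall which slides in a different direction. The inflow may carry an arbitrarily large secondary flow, with no symmetry or analyticity, as long as its direction turns monotonically with the height. With this direction as an independent variable the equations become a kinetic system, for which we find a convex entropy and obtain compactness from an averaging lemma. Far downstream the solutions converge in the mean to a Blasius layer. If the wall velocity has a positive downstream component, they also satisfy weak-strong uniqueness. A wall at rest is not covered.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the steady three-dimensional Prandtl equations at constant pressure,
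\begin{equation}\label{eq:prandtl}
\begin{gathered}
(\bu\cdot\nabla)\bu+w\,\del_z\bu=\del_z^2\bu,\qquad \nabla\cdot\bu+\del_z w=0,\\
(\bu,w)|_{z=0}=(\bW,0),\qquad \lim_{z\to\infty}\bu=\bU,\qquad \bu|_{x=0}=\bu_0 .
\end{gathered}
\end{equation}
Here $x>0$, $y\in\T=\R/\mathbb Z$, $z>0$ and $\nabla=(\del_x,\del_y)$. The unknowns are the tangential velocity $\bu=(u,v)$ and the normal velocity $w$. The outer velocity $\bU$ and the wall velocity $\bW$ are constant vectors such that
\begin{equation}\label{eq:UW}
\bU \text{ and } \bW \text{ are linearly independent},\qquad U_1>0,\qquad W_1\ge 0 .
\end{equation}

Layers of this kind are called shear-driven. The standard example is $\bU=(1,0)$, $\bW=(0,1)$, the no-slip layer on a cylinder which spins about its axis in an axial stream. The velocity has to turn from $\bW$ to $\bU$ across the layer. To describe the turning, write
\begin{equation}\label{eq:polar}
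\bu=\lambda\,\bb(s),\qquad \bb(s)=(b_1,b_2):=(1-e^{-s})\bU+e^{-s}\bW .
\end{equation}
The number $s\ge0$ labels the direction of $\bu$, and $\lambda>0$ is a normalized speed. If $\lambda\equiv1$, the velocity $\bu-\bW$ relative to the wall has the same direction at all heights. Any departure from this is called \emph{secondary flow}.

We assume that $\bu_0=\lambda_0\bb(s_0)$ with $\lambda_0,s_0\in C^1(\T\times[0,\infty))$, that $(\lambda_0,s_0)=(1,0)$ at $z=0$, and that for some $\Lambda\ge2$
\begin{equation}\label{eq:data}
\del_z s_0\ge\frac1\Lambda,\qquad \lambda_0\in I(s_0),\qquad\text{where } I(s):=\left\{\lambda\in[\Lambda^{-1},\Lambda]:\ |1-\lambda|\le\Lambda\lambda e^{-s}\right\}.
\end{equation}
Thus the inflow turns monotonically, and at large heights its speed settles at least as fast as its direction. Since $\Lambda$ is arbitrary, there is no smallness in \eqref{eq:data}. For instance $s_0=z$, $\lambda_0=\exp(a(y)ze^{-2z})$ is allowed for every $a\in C^1(\T)$.

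In two dimensions there is a global theory for large data. Oleinik solved the steady problem for all $x>0$ under a favorable pressure (see \cite{os}), and Serrin \cite{serrin} proved convergence to the self-similar layer. The unsteady problem is locally well posed for monotone profiles (\cite{os}, Alexandre, Wang, Xu, and Yang \cite{awxy}, Masmoudi and Wong \cite{mw}), and linearly ill posed near a shear flow with a nondegenerate critical point (G\'erard-Varet and Dormy \cite{gd}). For monotone data and favorable pressure, Xin and Zhang \cite{xz} constructed global weak solutions in Crocco's variables. Their regularity was established later by Xin, Zhang, and Zhao \cite{xzz} and by Jia, Lei, and Yuan \cite{jly}.

The solvability of the three-dimensional system is the third open problem in the book of Oleinik and Samokhin \cite{os}, and secondary flow is the recognized obstacle. The unsteady system is locally well posed for analytic data (Sammartino and Caflisch \cite{sc}) and Gevrey data (Li, Masmoudi, and Yang \cite{lmy}). Liu, Wang, and Yang obtained local classical solutions \cite{lwy1} and global weak solutions \cite{lwy2} under a structural assumption which excludes secondary flow. They also showed that the unsteady problem is ill posed near monotone shear flows with secondary flow \cite{lwy3}.

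For the steady system, the closest work is that of Shen, Wang, and Yang \cite{swy}, who prove stability of special background profiles under three-dimensional perturbations. Guo, Li, Ma, and Zhang \cite{glmz} justify the steady boundary layer expansion under axial symmetry. Two-dimensional layers over a moving wall are studied by Guo and Nguyen \cite{gn} and by Iyer \cite{iyer}. We know of no earlier global existence theorem for large three-dimensional data with secondary flow and without symmetry.

We adapt Crocco's transformation by using the direction $s$ in place of $z$. Regard $\lambda$ and $\tau:=\del_z s$ as functions of $(x,y,s)$, denote $\del_s$ by a prime, and set
\begin{equation}\label{eq:VJ}
V=(F,N):=\Big(\frac\lambda\tau,\frac{\lambda^2}\tau\Big),\qquad
\cJ=(J,K):=\Big(\tau'-\tau+\frac{2\tau\lambda'}\lambda,\ (\lambda\tau)'-\lambda\tau\Big).
\end{equation}
Lemma~\ref{lem:crocco} shows that \eqref{eq:prandtl} becomes
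\begin{equation}\label{eq:main}
TV+\cJ'=0,\qquad T:=b_1(s)\del_x+b_2(s)\del_y,\qquad \lambda=1\ \text{ and }\ J=0\ \text{ at } s=0 .
\end{equation}
This is a kinetic system whose velocity variable is $s$. The unknown $V$ determines $\lambda$ and $\tau$, and it takes values in the convex cone $\cC:=\{F>0,\ \Lambda^{-1}\le N/F\le\Lambda\}$. The datum $V_0$ which corresponds to $\bu_0$ is continuous and bounded. For $\lambda\equiv1$ both equations reduce to Crocco's equation, the subject of \cite{xz}. In general they are coupled at top order, and the pointwise and $BV$ estimates on which \cite{xz,lwy2} rest do not carry over.

Our replacement for those estimates is an entropy. Fix
\[
\theta:=10^{-4}\Lambda^{-4},\qquad m:=1-\theta,\qquad p:=1+\theta,\qquad \omega(s):=e^{-2\theta s},
\]
and define on $\cC$
\begin{equation}\label{eq:E}
E:=\Phi_+-\Phi_-,\qquad \Phi_+:=F^2(3\lambda^5+5\lambda^{-3}),\qquad \Phi_-:=F^m\big(2\Lambda^2-(\lambda-1)^2\big)^m .
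\end{equation}
With $Z:=\nabla_VE(V)$, we also put
\[
\Xi=(X,Y):=\Big(\frac{F'}F,\frac{\lambda'}\lambda\Big),\qquad \cP:=(1+\tau^p)(1+|\Xi|^2),\qquad \cD:=-\omega^{-1}(\omega Z)'\cdot\cJ .
\]
The symbol $\iint$ always denotes integration over $(y,s)\in\T\times(0,\infty)$.

A measurable function $V:(0,\infty)\times\T\times(0,\infty)\to\cC$ is \emph{admissible} if, for almost every $(x,y)$, the functions $\log F$ and $\log\lambda$ are locally absolutely continuous in $s\in[0,\infty)$ with $\lambda\in I(s)$ and $\lambda|_{s=0}=1$, and if
\begin{equation}\label{eq:norm}
[V]_L:=\esssup_{x<L}\iint\omega b_1F^2+\int_0^L\!\!\iint\omega\cP<\infty\qquad\text{for all }L>0 .
\end{equation}
An admissible $V$ is a \emph{weak solution} with datum $V_0$ if
\begin{equation}\label{eq:weak}
\int_0^\infty\!\!\iint\big(V\cdot T\varphi+\cJ\cdot\varphi'\big)+\iint b_1V_0\cdot\varphi|_{x=0}=0
\end{equation}
for all $\varphi=(\varphi_1,\varphi_2)\in C_c^\infty([0,\infty)\times\T\times[0,\infty))$ with $\varphi_2|_{s=0}=0$. Leaving $\varphi_1$ free at $s=0$ encodes the impermeability of the wall. A weak solution is \emph{dissipative} if, for almost every $x$,
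\begin{equation}\label{eq:dissipative}
\iint\omega b_1E(V(x))+\int_0^x\!\!\iint\omega\cD\le\iint\omega b_1E(V_0).
\end{equation}
All these integrals converge, by Lemmas~\ref{lem:entropy} and~\ref{lem:integrability}. Finally, a \emph{regular solution} on $[0,L]$ is a pointwise solution $\bar V$ of \eqref{eq:main} for $0\le x\le L$, with values in a compact subset of $\cC$, such that $\bar V$, $\nabla\bar V$, $\bar V'$ and $\bar V''$ are bounded and continuous.

\begin{theorem}[Main theorem]\label{thm:main}
Assume \eqref{eq:UW} and \eqref{eq:data}. Then \eqref{eq:main} has a dissipative weak solution $V$ with datum $V_0$, defined for all $x>0$, with the following properties.
\begin{enumerate}[(i)]
\item For almost every $(x,y)$, the height $z=\int_0^s\tau^{-1}$ is a $C^1$ diffeomorphism of $[0,\infty)$. Hence \eqref{eq:polar} defines a bounded velocity field $\bu(x,y,z)$ with $\del_zs>0$, $\bu|_{z=0}=\bW$, and $\bu\to\bU$ as $z\to\infty$.
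\item There is a smooth self-similar layer $\bu_B(z/\sqrt x)$, without secondary flow and depending only on $\bU$ and $\bW$, such that
\[
\lim_{R\to\infty}\frac1R\int_0^R\!\!\int_\T\ \sup_{z\ge0}\big|\bu(x,y,z)-\bu_B(z/\sqrt x)\big|\,dy\,dx=0 .
\]
\item If $W_1>0$ and $\bar V$ is a regular solution on $[0,L]$ with datum $V_0$, then $V=\bar V$ for $x<L$. The same holds for every dissipative weak solution with this datum.
\end{enumerate}
\end{theorem}

The theorem answers the global existence question for steady shear-driven layers with monotone turning. It does not settle the whole problem of Oleinik and Samokhin. The pressure is constant, and the motion of the wall is used in an essential way: it keeps the speed positive and fixes the range of directions. As in \cite{xz,lwy2}, the equations hold weakly in the transformed variables. We prove neither smoothness nor unconditional uniqueness.

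Section~\ref{sec:prelim} derives \eqref{eq:main} and its entropy estimates. Section~\ref{sec:compact} proves that approximate solutions are compact, and Section~\ref{sec:construct} constructs them. Part (iii) of the theorem is proved in Section~\ref{sec:unique} and part (ii) in Section~\ref{sec:blasius}. Two tools of a standard nature are proved in the appendix.

The letters $c$ and $C$ stand for positive constants which, unless stated otherwise, depend only on $\bU$, $\bW$ and $\Lambda$.

\section{Preliminary Lemmas}\label{sec:prelim}

We start with the change of variables. The normal velocity $w$, which causes the loss of a tangential derivative in \eqref{eq:prandtl}, is eliminated by it.

\begin{lemma}\label{lem:crocco}
Let $\bu=\lambda\bb(s)$ be smooth, with $\lambda>0$, $\del_zs>0$ and $s|_{z=0}=0$. There is a $w$ such that $(\bu,w)$ satisfies the differential equations and the wall conditions in \eqref{eq:prandtl} if and only if $V$ satisfies \eqref{eq:main}. In that case $w=\lambda Tz+J$, where $z=\int_0^s\tau^{-1}$.
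\end{lemma}

\begin{proof}
Put $D=\bu\cdot\nabla+w\del_z$. The quantities $\lambda$ and $\lambda e^{-s}$ are independent linear functions of $\bu$. So the momentum equations say that both are annihilated by $D-\del_z^2$, that is,
\[
D\lambda=\del_z^2\lambda,\qquad Ds=\del_z^2s-(\del_zs)^2+2\lambda^{-1}\del_z\lambda\,\del_zs .
\]
In the variables $(x,y,s)$ we have $\del_z=\tau\del_s$, $D=\lambda T+(Ds)\del_s$, and
\[
\nabla\cdot\bu+\del_zw=\tau\big[TF+(Ds/\tau)'\big].
\]
The three Prandtl equations are therefore equivalent to
\[
Ds=\tau J,\qquad TF+J'=0,\qquad F\,T\lambda+J\lambda'=(\tau\lambda')' .
\]
Because $w=Dz=\lambda Tz+Ds/\tau$, the first of these is the formula for $w$. Given the second, the third is equivalent to $TN+K'=0$, since
\begin{equation}\label{eq:K}
N=\lambda F,\qquad K=\lambda J-\tau\lambda' .
\end{equation}
At $s=0$ we have $\bu=\lambda\bW$ and $w=J$, which gives the wall conditions.
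\end{proof}

The next lemma is the heart of the paper. The entropy $\Phi_+$ keeps $\tau$ from being too small, so that monotonicity survives in the limit. The entropy $\Phi_-$ keeps $\tau$ from being too large, so that the flux does not concentrate. A third entropy,
\[
\Phi_0:=F(\lambda-1)^2,
\]
measures the secondary flow. We write $Z_\pm$ and $Z_0$ for the gradients of $\Phi_\pm$ and $\Phi_0$ with respect to $V$.

\begin{lemma}[Entropy Estimates]\label{lem:entropy}
On $\cC$ we have $\nabla_V^2\Phi_+\ge c\,\mathrm{Id}$, while $\Phi_-$ is concave and $\Phi_0$ is convex. For all three functions, $\del_N\Phi=0$ when $\lambda=1$. If $V(s)$ is locally absolutely continuous with values in $\cC$, then almost everywhere:
\begin{enumerate}[(i)]
\item $Z_0'\cdot\cJ\le0$.
\item $(e^{-as}Z_+)'\cdot\cJ\le e^{-as}(C-c|\Xi|^2)$ for every $a\in[0,1]$.
\item There is a smooth function $h=h(V)\ge0$, with $h+|h'|\le C\tau^p(1+|\Xi|)$, such that
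\[
(\omega Z_-)'\cdot\cJ+(\omega h)'\ge c\,\omega\tau^p(1+|\Xi|^2).
\]
\item The function $\cD_0:=\cD+\omega^{-1}(\omega h)'$ is a polynomial of degree two in $\Xi$, with coefficients smooth in $V$ and positive definite quadratic part. It satisfies $c\cP-C\le\cD_0\le C\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Phi_+=3N^5F^{-3}+5F^5N^{-3}$. The Hessian of each monomial is homogeneous of degree zero, and it is positive definite because $20\cdot12>15^2$. Let $G(\lambda)=2\Lambda^2-(\lambda-1)^2$, which takes values in $[\Lambda^2,2\Lambda^2]$. Since $G$ is concave, so are $FG(N/F)$ and its $m$-th power $\Phi_-$. In the same way $\Phi_0$ is convex. Each entropy has the form $\Phi=F^\ell g(\lambda)$ with $g_\lambda(1)=0$, which gives the claim about $\del_N\Phi$.

For any $\Phi$ of this form, $\Phi_N=F^{\ell-1}g_\lambda$ and $\Phi_F+\lambda\Phi_N=\ell F^{\ell-1}g$. By \eqref{eq:K},
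\begin{align*}
\nabla_V\Phi\cdot\cJ&=\ell F^{\ell-1}gJ-\Phi_N\tau\lambda',\\
(\nabla_V\Phi)'\cdot\cJ&=\big[(\ell F^{\ell-1}g)'-\lambda'\Phi_N\big]J-\Phi_N'\tau\lambda' .
\end{align*}
For $\Phi_0$ the square bracket vanishes, so $Z_0'\cdot\cJ=-2\tau(\lambda')^2$. This is (i).

When $g>0$, put $H=\tau F^{\ell-1}g$, $\alpha=\lambda g_\lambda/g$ and $\gamma=\lambda^2g_{\lambda\lambda}/g$. Since $J=\tau(3Y-X-1)$, the two formulas become
\begin{equation}\label{eq:identities}
\begin{aligned}
\nabla_V\Phi\cdot\cJ&=H\big[\ell(3Y-X-1)-\alpha Y\big],\\
(\nabla_V\Phi)'\cdot\cJ&=-H\big[q+(\ell-1)(\ell X+\alpha Y)\big],
\end{aligned}
\end{equation}
where
\[
q=\ell(\ell-1)X^2+(\ell-1)(2\alpha-3\ell)XY+\big(\gamma-3(\ell-1)\alpha\big)Y^2 .
\]

Take $\ell=2$. Then $H=\lambda g$ is bounded above and below. The choices $g=\lambda^5$ and $g=\lambda^{-3}$ give
\[
q=2X^2+4XY+5Y^2\qquad\text{and}\qquad q=2X^2-12XY+21Y^2 .
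\]
Both forms are positive definite, and all other terms in \eqref{eq:identities} are affine in $\Xi$. This proves (ii).

Now take $\ell=m$ and $g=G^m$. Then $H=\lambda gF^{-p}$ is comparable to $\tau^p$. Moreover $|\alpha|\le2$ and $\gamma\le-2m\lambda^2/G\le-m\Lambda^{-4}\le-9000\,\theta$. Consequently
\[
-q/\theta\ge mX^2-7|XY|+8994\,Y^2\ge\tfrac12X^2+8000\,Y^2 .
\]
From \eqref{eq:identities} and $\omega'=-2\theta\omega$ we get
\begin{align*}
(\omega Z_-)'\cdot\cJ&=\omega H\big[-q+3\theta mX+\theta(3\alpha-6m)Y+2\theta m\big],\\
(\omega H)'&=\omega H\big[-pX+(1+\alpha)Y-2\theta\big].
\end{align*}
The choice $h=(3\theta m/p)H$ cancels the term which is linear in $X$. What remains is
\begin{align*}
(\omega Z_-)'\cdot\cJ+(\omega h)'&\ge\theta\omega H\big[\tfrac12X^2+8000\,Y^2-21|Y|+1\big]\\
&\ge\tfrac12\theta\omega H(1+|\Xi|^2).
\end{align*}
This proves (iii). Statement (iv) follows from (ii) with $a=2\theta$, from (iii), and from the formulas just obtained.
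\end{proof}

If $V$ is admissible, then $\omega h\in W^{1,1}(0,\infty)$ for almost every $(x,y)$. Therefore
\begin{equation}\label{eq:D0}
\int_0^\infty\omega\cD\,ds=\int_0^\infty\omega\cD_0\,ds+h|_{s=0}.
\end{equation}

When $W_1=0$, the weight $b_1$ in \eqref{eq:norm} vanishes at the wall. The following lemma shows that $F$ still cannot concentrate there.

\begin{lemma}\label{lem:integrability}
Every admissible $V$ satisfies
\[
\int_0^L\!\!\iint\omega|\cJ|^p+\int_0^L\!\!\int_\T\int_0^{1/2}s^{-1/2}F\le C(1+L)[V]_L .
\]
If $V$ is a weak solution, then \eqref{eq:weak} holds for every $\varphi\in C^1$ which vanishes for large $x$, has $\varphi_2|_{s=0}=0$, and is $O(\omega)$ together with its first derivatives.
\end{lemma}

\begin{proof}
We have $|\cJ|\le C\tau(1+|\Xi|)$ and $p\le2$, so $|\cJ|^p\le C\cP$. Since $b_1\ge cs$ on $(0,1)$, an integration by parts gives
\[
\int_0^1s^{-1/2}(1-s)F\,ds\le2\int_0^1s^{1/2}F(1+|X|)\,ds\le C\int_0^1(b_1F^2+\cP)\,ds .
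\]
In particular $\omega(|V|+|\cJ|)$ is integrable for $x<L$. The last assertion follows by cutting off $\varphi$ at large $s$ and smoothing it.
\end{proof}

To return to the variable $z$, we must know that the direction of $\bU$ is not reached at a finite height.

\begin{lemma}\label{lem:height}
Let $V$ be a weak solution whose datum is bounded and has $N_0\ge0$. Suppose that for every $S\ge2$ and almost every $x$
\begin{equation}\label{eq:S}
\iint e^{-s/S}b_1F^2\le CS(1+x).
\end{equation}
Then $\int_0^\infty\tau^{-1}ds=\infty$ for almost every $(x,y)$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on a fixed $L>0$. Let $\chi(x)\ge0$ be a cutoff equal to $1$ on $[0,L]$. Let $\zeta(s)\in[0,1]$ be smooth, zero near $0$, and equal to $1$ for $s\ge1$. For $0<\eps<1$ set
\[
f(\eta)=(\eta+\eps)^{1/S}-\eps^{1/S},\qquad \phi(s)=\zeta(s)f(e^{-s})\le e^{-s/S}.
\]
By Lemma~\ref{lem:integrability} we may take $\varphi=(0,\chi\phi)$ in \eqref{eq:weak}. Since $\int K\phi'\,ds=-\int\lambda\tau(\phi''+\phi')\,ds$, we obtain from \eqref{eq:S}
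\[
-\int_0^\infty\!\!\iint\chi\lambda\tau(\phi''+\phi')\le\int_0^\infty\!\!\iint|\del_x\chi|\,b_1Ne^{-s/S}\le CS .
\]
For $s\le1$ the factor $\phi''+\phi'$ is bounded uniformly in $S$ and $\eps$. For $s\ge1$ it equals $e^{-2s}f_{\eta\eta}(e^{-s})\le0$, and it tends to $-S^{-1}(1-S^{-1})e^{-s/S}$ as $\eps\to0$. Fatou's lemma yields
\[
\int_0^L\!\!\int_\T\int_S^{2S}\tau\le CS^2 .
\]
By Fatou's lemma again, $\liminf_{S\to\infty}S^{-2}\int_S^{2S}\tau\,ds<\infty$ for almost every $(x,y)$. Since $\int_S^{2S}\tau^{-1}\ge S^2/\int_S^{2S}\tau$, the integral of $\tau^{-1}$ diverges at such points.
\end{proof}

\section{Compactness}\label{sec:compact}

In this section we show that the bound \eqref{eq:norm} is enough to pass to the limit in the equations. The result will be applied twice, to a splitting scheme and to rescalings of a fixed solution.

\begin{proposition}[Compactness]\label{prop:compact}
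Let $V_0$ be bounded, and let $V^n$ be admissible with $\sup_n[V^n]_L<\infty$ for all $L$. Suppose that $V^n$ satisfies \eqref{eq:weak} with the right side replaced by
\begin{equation}\label{eq:errors}
\int_0^\infty\!\!\iint\big(r_0^n\cdot\varphi+r_1^n\cdot\del_x\varphi+r_2^n\cdot\del_y\varphi+r_3^n\cdot\del_y\varphi'\big)+\iint r_4^n\cdot\varphi|_{x=0},
\end{equation}
where each $r_i^n$ tends to $0$ in $L^p$ on bounded sets.

Then there is a weak solution $V$ with datum $V_0$ such that, along a subsequence, $V^n\to V$ in $L^1$ and $\Xi^n\rightharpoonup\Xi$ in $L^2$ on bounded sets. For almost every $(x,y)$, the convergence of $V^n$ is locally uniform in $s\ge0$. Moreover, for all $L$,
\[
\int_0^L\!\!\iint\omega\cD\le\liminf_{n\to\infty}\int_0^L\!\!\iint\omega\cD^n .
\]
\end{proposition}

The entropy controls derivatives in $s$ only. In the first step we obtain compactness in $x$ and $y$ from an averaging lemma, and combine the two by mollifying in $s$. This argument is familiar for scalar kinetic equations; we use it in the form found in the proof of Proposition 4.1 of Stokols \cite{stokols}. The second step keeps the limit away from the vertex of $\cC$ and recovers the wall condition. The third treats the nonlinear terms.

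\begin{proof}
Constants here may depend on the sequence and on the bounded set under consideration.

\step{Strong convergence}

On compact subsets of $\{x>0,\ s>0\}$, the sequence $V^n$ is bounded in $L^2$. Let $V$ be a weak limit. By Lemma~\ref{lem:integrability} the fluxes $\cJ^n$ are bounded in $L^p$. In the sense of distributions
\[
TV^n=-(\cJ^n)'-r_0^n+\del_xr_1^n+\del_yr_2^n-\del_y(r_3^n)' .
\]
Let $\rho_\eps$ be a mollifier in $s$, supported in $(-\eps,\eps)$. Lemma~\ref{lem:averaging} shows that for each fixed $s>\eps$, the function $\rho_\eps*V^n$ converges to $\rho_\eps*V$ locally in $L^1(dx\,dy)$. By dominated convergence the same holds in all three variables. On the other hand $|(V^n)'|\le CF^n|\Xi^n|$ is locally bounded in $L^1$, so
\[
\|V^n-\rho_\eps*V^n\|_{L^1}\le C\eps
\]
on compact sets. Hence $V^n\to V$ locally in $L^1$. By Lemma~\ref{lem:integrability} and \eqref{eq:norm}, the convergence extends up to $s=0$ and $x=0$. We may assume that it holds almost everywhere.

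\step{Positivity and traces}

Since $1/F^n\le\Lambda\tau^n$ is bounded in $L^p$, Fatou's lemma gives $F>0$ almost everywhere. Thus $V\in\cC$ and $\lambda\in I(s)$. The functions $P^n=(\log F^n,\log\lambda^n)$ are bounded in $L^3$ on bounded sets, so they converge to $P=(\log F,\log\lambda)$ in $L^2$. Their derivatives $\Xi^n$ are bounded in $L^2$, so they converge weakly to $P'=\Xi$. The inequality
\[
\|f\|_{L^\infty(0,L)}^2\le C\|f\|_{L^2(0,L)}\|f\|_{H^1(0,L)}
\]
shows that $\sup_{s\le L}|P^n-P|\to0$ in $L^2((0,L)\times\T)$. A further subsequence then converges locally uniformly in $s$ for almost every $(x,y)$. In particular $\lambda|_{s=0}=1$.

\step{The nonlinear terms}

By Egorov's theorem we can remove a set of arbitrarily small measure from any bounded set, so that on the remainder $V^n$ converges uniformly and eventually stays in a compact subset of $\cC$. The flux is affine in $\Xi$, with coefficients continuous in $V$, so $\cJ^n\rightharpoonup\cJ$ on the remainder. The removed set contributes little, because $\cJ^n$ is bounded in $L^p$ and $p>1$. This gives \eqref{eq:weak}.

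The same reduction shows that the integral of any nonnegative, convex, quadratic polynomial in $\Xi$, with coefficients continuous in $V$ and $s$, is lower semicontinuous along the sequence. Applying this to $\omega\cP$, and Fatou's lemma to $\omega b_1F^2$, we see that $V$ is admissible. Applying it to $\omega(\cD_0+C)$, and Fatou's lemma to the trace term in \eqref{eq:D0}, we obtain the last assertion.
\end{proof}

\section{Construction of Solutions}\label{sec:construct}

We now prove existence, together with bounds which have the correct growth in $x$ for the rescaling in Section~\ref{sec:blasius}.

\begin{proposition}[Existence]\label{prop:exist}
Assume \eqref{eq:UW} and \eqref{eq:data}. There is a dissipative weak solution with datum $V_0$ which satisfies \eqref{eq:S} and, for almost every $x$,
\begin{gather}
\int_0^x\!\!\iint\omega|\Xi|^2\le C(1+x),\qquad \int_0^x\!\!\iint\omega\tau^p(1+|\Xi|^2)\le C(1+x)^{m/2},\label{eq:growth}\\
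\iint b_1F(\lambda-1)^2\le C .\label{eq:secondary}
\end{gather}
\end{proposition}

Like Xin and Zhang \cite{xz}, we split the equation into a viscous part and a transport part. Our viscous part is the Prandtl system without dependence on $y$, which decouples in von Mises variables and is solved in Lemma~\ref{lem:planar}. Our transport part is an upwind step in $y$. It replaces $V$ by a convex combination of its values, so it respects all three entropies. The proof defines the scheme, estimates it, checks its consistency, and passes to the limit.

Call a smooth profile $V:[0,\infty)\to\cC$ \emph{prepared} if $\lambda\in I(s)$ for all $s$, if $(\lambda,\tau)=(1,e^s)$ near $s=0$, and if $(\lambda,\tau)=(1,1)$ for large $s$. Every bounded continuous profile in $\cC$ with $\lambda\in I(s)$ is a bounded pointwise limit of prepared profiles on $s>0$. Indeed, $1$ is an interior point of the interval $I(s)$, so we can shrink $\lambda$ slightly towards $1$, modify the profile at both ends, and mollify.

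\begin{proof}
After replacing $y$ by $\pm(y-xU_2/U_1)$, we may assume $U_2=0$ and $W_2>0$. This changes only $b_2$, which becomes $W_2e^{-s}>0$.

\step{The scheme}

Let $n$ be a large integer. Replace $W_1$ by $W_1+1/n$, so that $b_1$ is replaced by $b_1^n=b_1+e^{-s}/n\ge c/n$. Put
\[
\delta=n^{-3},\qquad x_j=j\delta,\qquad \mu(s)=\frac{n\delta b_2}{b_1^n}\le\frac{W_2}n\le\frac12 .
\]
Divide $\T$ into $n$ equal cells. The profiles constructed below are constant in $y$ on each cell. Let $V_0^-$ consist of the cell averages of $V_0$.

Given $V_j^-$, define
\[
V_j^*(y,s)=(1-\mu)V_j^-(y,s)+\mu V_j^-(y-1/n,s).
\]
This preserves the constraint $\lambda\in I(s)$, which is convex in $V$. By dominated convergence we can choose $V_j^+$, prepared on each cell, such that $e_j:=V_j^+-V_j^*$ satisfies
\begin{equation}\label{eq:prepare}
\iint e^{-s/n}\Big(|e_j|^2+\sum_\pm|\Phi_\pm(V_j^+)-\Phi_\pm(V_j^*)|\Big)+\iint|\Phi_0(V_j^+)-\Phi_0(V_j^*)|\le\delta^3 .
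\end{equation}
On $[x_j,x_{j+1})$ let $V^n$ be the solution, given by Lemma~\ref{lem:planar}, of
\begin{equation}\label{eq:viscous}
b_1^n\del_xV+\cJ'=0,\qquad \lambda=1\ \text{ and }\ J=0\ \text{ at }s=0,\qquad V(x_j)=V_j^+ .
\end{equation}
Let $V_{j+1}^-$ be its value at the end of the interval, and repeat. We drop the index $n$ from $V^n$ until the last step. On $[x_j,x_{j+1})$ we write $V^\flat=V_j^-$ and $e=e_j$.

\step{Entropy bounds}

Let $(\varpi,\Phi)$ be one of the pairs $(e^{-s/S},\Phi_+)$ with $2\le S\le n$, $(\omega,-\Phi_-)$, or $(1,\Phi_0)$. Multiply \eqref{eq:viscous} by $\varpi\nabla_V\Phi$ and integrate. There is no contribution from the wall, where $J=0$ and $\del_N\Phi=0$. There is none from infinity, where $\cJ$ is bounded and $\varpi\nabla_V\Phi\to0$. Thus, between the points $x_j$,
\begin{equation}\label{eq:balance}
\frac d{dx}\iint\varpi b_1^n\Phi(V)=\iint(\varpi\nabla_V\Phi)'\cdot\cJ .
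\end{equation}
The upwind step does not increase $\iint\varpi b_1^n\Phi$, because $\Phi$ is convex and $\mu$ does not depend on $y$. For the uniformly convex $\Phi_+$ it decreases this quantity by at least
\[
c\,n\delta\iint\varpi b_2\,|V_j^-(y)-V_j^-(y-1/n)|^2 .
\]
The errors \eqref{eq:prepare} made up to the position $x$ add up to at most $C\delta^2(1+x)$.

Now insert Lemma~\ref{lem:entropy} into \eqref{eq:balance}, and recall that $V_0$ is bounded. For $\Phi_+$ we find
\begin{equation}\label{eq:plus}
\iint e^{-s/S}b_1^nF^2(x)+\int_0^x\!\!\iint e^{-s/S}\Big(|\Xi|^2+nb_2|V^\flat(y)-V^\flat(y-1/n)|^2\Big)\le CS(1+x).
\end{equation}
For large $n$ this includes the weight $\omega$. For $\Phi_-$ we use $\int(\omega h)'\,ds\le0$, then H\"older's inequality and \eqref{eq:plus}:
\begin{equation}\label{eq:minus}
\begin{aligned}
\int_0^x\!\!\iint\omega\tau^p(1+|\Xi|^2)&\le C\iint\omega b_1^nF^m(x)+C\delta^2(1+x)\\
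&\le C(1+x)^{m/2}+C\delta^2(1+x).
\end{aligned}
\end{equation}
For $\Phi_0$, since $|\lambda_0-1|\le Ce^{-s}$, we get
\begin{equation}\label{eq:zero}
\iint b_1^nF(\lambda-1)^2\le C+C\delta^2(1+x).
\end{equation}
Finally, adding the balances for $\Phi_+$ and $-\Phi_-$ with the weight $\omega$, and using Jensen's inequality for $V_0^-$, gives
\begin{equation}\label{eq:total}
\iint\omega b_1^nE(V(x))+\int_0^x\!\!\iint\omega\cD\le\iint\omega b_1^nE(V_0)+C\delta^2(1+x).
\end{equation}
By \eqref{eq:plus} and \eqref{eq:minus}, the quantity $[V]_L$ is bounded uniformly in $n$.

\step{Consistency}

Let $Af(y)=n\int_{y-1/n}^yf$, so that $b_1^n(V_j^*-V_j^-)=-\delta b_2\del_yAV_j^-$. On $[x_j,x_{j+1})$ set
\[
\hat V=V-\frac{x_{j+1}-x}\delta\,(V_j^+-V_j^-).
\]
This function is continuous in $x$, equals $V_0^-$ at $x=0$, and solves
\[
b_1^n\del_x\hat V+b_2\del_yAV^\flat+\cJ'=\delta^{-1}b_1^ne .
\]
For a test function $\varphi$ we have $\cJ\cdot\varphi=0$ at the wall. Hence
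\begin{equation}\label{eq:schemeweak}
\int_0^\infty\!\!\iint\Big(b_1^n\hat V\cdot\del_x\varphi+b_2AV^\flat\cdot\del_y\varphi+\cJ\cdot\varphi'+\delta^{-1}b_1^ne\cdot\varphi\Big)+\iint b_1^nV_0^-\cdot\varphi|_{x=0}=0 .
\end{equation}

We compare this with \eqref{eq:weak}. All norms in the rest of this step are taken over a fixed bounded set, on which the constants may depend. Clearly $b_1^nV_0^-\to b_1V_0$ in $L^2$, and $\|\delta^{-1}e\|_2^2\le C\delta$ by \eqref{eq:prepare}. By \eqref{eq:plus} and $b_1^n\ge c/n$, the $L^2$ norms of $V$ and $V^\flat$ are $O(n^{1/2})$. Since $\mu$ and $b_1^n-b_1$ are $O(1/n)$, it follows that
\[
\|V_j^+-V_j^-\|_2+\|b_1^n\hat V-b_1V\|_2\le Cn^{-1/2}.
\]
Next, $|AV^\flat-V^\flat|\le|V^\flat(y)-V^\flat(y-1/n)|$, so \eqref{eq:plus} gives $\|AV^\flat-V^\flat\|_2\le Cn^{-1/2}$.

It remains to replace $V^\flat$ by $V$. From \eqref{eq:viscous},
\[
V^\flat-V=V_j^--V_j^++\frac{\Gamma'}{b_1^n},\qquad \Gamma:=\int_{x_j}^x\cJ .
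\]
We have $\|\Gamma\|_p\le C\delta$ by Lemma~\ref{lem:integrability}, and $\Gamma\cdot\del_y\varphi=0$ at the wall. So
\[
\iint\frac{b_2}{b_1^n}\Gamma'\cdot\del_y\varphi=-\iint\Big(\frac{b_2}{b_1^n}\Big)'\Gamma\cdot\del_y\varphi-\iint\frac{b_2}{b_1^n}\Gamma\cdot\del_y\varphi' .
\]
Both coefficients on the right are $O(n^2)$, and $n^2\delta\to0$. We conclude that \eqref{eq:schemeweak} is \eqref{eq:weak} with an error of the form \eqref{eq:errors}.

\step{The limit}

Proposition~\ref{prop:compact} gives a weak solution $V$. Since $E\ge-C$ and $b_1^n\to b_1$ uniformly, Fatou's lemma and the lower semicontinuity of the dissipation turn \eqref{eq:total} into \eqref{eq:dissipative}. In the same way \eqref{eq:plus}, \eqref{eq:minus} and \eqref{eq:zero} give \eqref{eq:S}, \eqref{eq:growth} and \eqref{eq:secondary}.
\end{proof}

For almost every $(x,y)$, the function $\tau$ is continuous and positive in $s$. Also $|\lambda\bb(s)-\bU|\le Ce^{-s}$ whenever $\lambda\in I(s)$. Together with Lemma~\ref{lem:height}, this proves part (i) of Theorem~\ref{thm:main}.

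\section{Weak-Strong Uniqueness}\label{sec:unique}

Part (iii) of Theorem~\ref{thm:main} is a special case of the following stability estimate.

\begin{proposition}\label{prop:unique}
Assume $W_1>0$. Let $\bar V$ be a regular solution on $[0,L]$, and let $V$ be a dissipative weak solution whose datum $V_0$ is bounded with values in $\cC$. Then for almost every $x<L$
\[
\iint\omega|V(x)-\bar V(x)|^2\le C\iint\omega|V_0-\bar V(0)|^2,
\]
where $C$ depends also on $\bar V$ and $L$.
\end{proposition}

We use the relative entropy method of Dafermos \cite{dafermos} and DiPerna \cite{diperna}. The first step derives the relative entropy inequality, and the second bounds its right side pointwise. The delicate region is where $\tau$ is large, because there the flux is large while the relative entropy stays bounded. It is handled by the extra power of $\tau$ in the dissipation.

\begin{proof}
Bars denote quantities evaluated at $\bar V$. Constants may depend on $\bar V$ and $L$.

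\step{The relative entropy}

Set
\[
\cR(x)=\iint\omega b_1\big[E(V)-E(\bar V)-\bar Z\cdot(V-\bar V)\big],
\]
with $V_0$ in place of $V$ when $x=0$. The function $E$ is uniformly convex and $O(1+F^2)$, and $\bar V$ lies in a compact subset of $\cC$. So the bracket is comparable to $|V-\bar V|^2$. Also $b_1\ge c$.

The second components of $Z$ and $\bar Z$ vanish at the wall. By Lemma~\ref{lem:integrability} we can therefore test \eqref{eq:weak} with $\omega\bar Z$ times a cutoff in $x$. We subtract the result from \eqref{eq:dissipative}, and use
\[
T\big(E(\bar V)-\bar Z\cdot\bar V\big)=-\bar V\cdot T\bar Z,\qquad T\bar Z=-\nabla_V^2E(\bar V)\bar\cJ' .
\]
For almost every $x$ this gives
\[
\cR(x)-\cR(0)\le\int_0^x\!\!\iint\Big[\big(\omega(Z-\bar Z)\big)'\cdot\cJ+\omega\nabla_V^2E(\bar V)(V-\bar V)\cdot\bar\cJ'\Big].
\]
From the definitions,
\begin{equation}\label{eq:crude}
|Z|+|Z'|+|\cJ|\le C(1+F+\tau)(1+|\Xi|),
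\end{equation}
and the right side is integrable against $\omega$. The function $\omega(Z-\bar Z)\cdot\bar\cJ$ vanishes at the wall, since $\bar J=0$ there. So its $s$-derivative has integral zero. Subtracting this derivative, we arrive at
\begin{equation}\label{eq:relative}
\cR(x)-\cR(0)\le\int_0^x\!\!\iint\omega\cG,
\end{equation}
where
\[
\cG=\omega^{-1}\big(\omega(Z-\bar Z)\big)'\cdot(\cJ-\bar\cJ)-\big[Z-\bar Z-\nabla_V^2E(\bar V)(V-\bar V)\big]\cdot\bar\cJ' .
\]
By \eqref{eq:crude},
\begin{equation}\label{eq:GD}
|\cG+\cD|\le C(1+F+\tau)(1+|\Xi|).
\end{equation}

\step{The pointwise bound}

Take $\eps>0$ so small that $4\eps\le\bar F\le1/(2\eps)$. Let $\chi(F)\ge0$ be smooth, equal to $1$ for $F\le\eps$ and to $0$ for $F\ge2\eps$. Put
\[
\tilde\cG=\cG-\omega^{-1}(\omega\chi h)' .
\]
Since $\chi h\ge0$ at the wall, \eqref{eq:relative} remains true with $\tilde\cG$ in place of $\cG$. We claim that
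\begin{equation}\label{eq:claim}
\tilde\cG\le C|V-\bar V|^2 .
\end{equation}

Where $F\le\eps$ we have $\tilde\cG=\cG+\cD-\cD_0$ and $\tau\ge1/(\Lambda\eps)$. By \eqref{eq:GD} and Lemma~\ref{lem:entropy}(iv),
\[
\tilde\cG\le C\tau(1+|\Xi|)-c\tau^p(1+|\Xi|^2),
\]
with constants independent of $\eps$. As $p>1$, this is negative if $\eps$ is small enough. We fix such an $\eps$.

Where $F\ge1/\eps$, the function $\tau$ is bounded, so $\cD\ge c|\Xi|^2-C$. Then \eqref{eq:GD} gives
\[
\tilde\cG=\cG\le CF(1+|\Xi|)-c|\Xi|^2\le CF^2\le C|V-\bar V|^2 .
\]

In the remaining region $V$ lies in a compact subset of $\cC$. Write $\cJ=-B(V)V'-(\tau,\lambda\tau)$, with a smooth matrix $B$. The form $\xi\mapsto\nabla_V^2E(V)\xi\cdot B(V)\xi$ is the quadratic part of $\cD$, expressed in terms of $\xi=V'$. It is therefore uniformly positive definite. Since $\bar V'$ is bounded,
\begin{align*}
(Z-\bar Z)'&=\nabla_V^2E(V)(V'-\bar V')+O(|V-\bar V|),\\
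\cJ-\bar\cJ&=-B(V)(V'-\bar V')+O(|V-\bar V|).
\end{align*}
Taylor's theorem and Young's inequality now give
\[
\cG\le-c|V'-\bar V'|^2+C|V-\bar V|^2 .
\]
The difference $\tilde\cG-\cG$ is at most $C(1+|V'-\bar V'|)$. It vanishes unless $F<2\eps$, in which case $|V-\bar V|\ge2\eps$. So it can be absorbed, and \eqref{eq:claim} holds.

We have shown that $\cR(x)\le\cR(0)+C\int_0^x\cR$. Gronwall's inequality finishes the proof.
\end{proof}

\section{Convergence to the Blasius Layer}\label{sec:blasius}

It remains to prove part (ii) of Theorem~\ref{thm:main}. Seen from far downstream, the inflow has zero thickness and the period in $y$ is infinitely short. We first show that the limiting problem has only one solution, and then apply Proposition~\ref{prop:compact} to the rescaled flow.

\begin{lemma}\label{lem:leading}
There is at most one weak solution with datum $0$ which is independent of $y$ and has $\lambda\equiv1$. If it exists, it has the form $F=\sqrt x\,f(s)$ with $f$ smooth and positive, it solves \eqref{eq:main} classically for $x>0$, and it does not depend on $\Lambda$.
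\end{lemma}

\begin{proof}
For such a solution $\tau=1/F$ and $J=\tau'-\tau$. Put $M(x,s)=\int_0^sb_1F$. In \eqref{eq:weak} take $\varphi_2=0$ and $\varphi_1=\int_s^\infty\chi$, where $\chi(x,s)$ is any smooth function of compact support. The result is
\begin{equation}\label{eq:M}
M(x,s)=\int_0^x(\tau-\tau')\,dx .
\end{equation}
By \eqref{eq:norm} we have $M=O(e^{\theta s})$ for bounded $x$, and $\omega(\tau+|\tau'|)$ is integrable there.

Let $\tilde M$ and $\tilde\tau$ be the differences of these quantities for two solutions. Then $e^{-s}\del_x\tilde M=-(e^{-s}\tilde\tau)'$, and $\tilde M$ vanishes for $x=0$ and for $s=0$. The bounds above allow us to multiply by $\tilde M$ and integrate by parts:
\[
\frac12\int_0^\infty e^{-s}\tilde M(x,s)^2\,ds=\int_0^x\!\!\int_0^\infty e^{-s}b_1(F_1-F_2)\Big(\frac1{F_1}-\frac1{F_2}\Big)\le0 .
\]
So the solutions agree. The argument needs only $\theta\le1/4$, and it applies even if the two solutions have different values of $\Lambda$.

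For every $R>0$, the function $R^{-1/2}F(Rx,s)$ gives another solution of the same kind. Hence $M=\sqrt x\,M(1,s)$ and $F=\sqrt x\,f(s)$, where $f$ is continuous and positive. Now \eqref{eq:M} reads
\[
\frac1f-\Big(\frac1f\Big)'=\frac12\int_0^sb_1f .
\]
This shows that $f$ is smooth and that $J=0$ at the wall.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $V$ be the solution of Proposition~\ref{prop:exist}. For integers $k\ge1$ define
\[
V^k(x,y,s)=k^{-1/2}V(kx,ky,s).
\]
Then $\tau^k=k^{1/2}\tau(kx,ky,s)$, while $\lambda$ and $\Xi$ are only reparametrized. So $V^k$ is a weak solution, its datum tends to $0$ uniformly, and its velocity field is $\bu^k(x,y,z)=\bu(kx,ky,\sqrt k\,z)$.

The bound \eqref{eq:S} and the first bound in \eqref{eq:growth} hold for $V^k$ with the same constants. So does the second, because $p+m=2$:
\[
\int_0^x\!\!\iint\omega(\tau^k)^p(1+|\Xi^k|^2)\le Ck^{p/2-1}(1+kx)^{m/2}\le C(1+x)^{m/2}.
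\]
Thus Proposition~\ref{prop:compact} applies to every subsequence, and produces a weak solution $V^\infty$ with datum $0$. It is independent of $y$, since $V^k$ has period $1/k$. It has $\lambda\equiv1$, since $F^\infty>0$ and \eqref{eq:secondary} gives
\[
\iint b_1F^k(\lambda^k-1)^2\le Ck^{-1/2}.
\]
So $V^\infty$ is the solution described in Lemma~\ref{lem:leading}. It inherits \eqref{eq:S}, and Lemma~\ref{lem:height} shows that $\int_0^\infty f=\infty$. By Lemma~\ref{lem:crocco} it corresponds to a smooth Prandtl layer $\bu_B(z/\sqrt x)$. In the variable $\zeta=z/\sqrt x$ this layer solves the Blasius problem
\[
2\del_\zeta^2\bu_B+\Big(\int_0^\zeta u_B\Big)\del_\zeta\bu_B=0,\qquad \bu_B(0)=\bW,\qquad \bu_B(\infty)=\bU .
\]

Along the extracted subsequence, for almost every $(x,y)$, we have $V^k\to V^\infty$ locally uniformly in $s$. The heights and their inverse functions then converge locally uniformly, and so does $\bu^k(x,y,\cdot)$. The convergence is in fact uniform in $z\ge0$, because $|\bu^k-\bU|\le Ce^{-s}$ and $s$ increases with $z$. By dominated convergence,
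\[
\frac1k\int_0^k\!\!\int_\T\sup_z\big|\bu-\bu_B(z/\sqrt x)\big|=\int_0^1\!\!\int_\T\sup_z\big|\bu^k-\bu_B(z/\sqrt x)\big|\longrightarrow0 .
\]
The original subsequence was arbitrary, so the whole sequence converges. Since the integrand is bounded, we may replace $k$ by a real parameter $R$.
\end{proof}

\appendix

\section{Two Technical Lemmas}\label{sec:appendix}

The first lemma solves the viscous part of the scheme. We use the classical fact (see \cite{lsu}) that the Dirichlet problem on a half-line, for a scalar equation which is either linear and uniformly parabolic or equal to $\del_xu=\del_\psi(u\del_\psi u)$ with data bounded away from zero, has a global smooth solution. Here the coefficients and data are assumed smooth, bounded with all derivatives, and compatible to all orders. All derivatives of the solution are then bounded for bounded $x$.

\begin{lemma}\label{lem:planar}
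Assume \eqref{eq:UW} with $W_1>0$. Every prepared profile is the datum of a smooth solution $V(x,s)\in\cC$ of \eqref{eq:main} on $0\le x\le1$, independent of $y$, with $\lambda\in I(s)$. As $s\to\infty$, the function $V-(1,1)$ and its $s$-derivatives tend to zero uniformly in $x$.
\end{lemma}

\begin{proof}
Express the datum $\lambda\bb(s)$ as a function $\bu_*$ of the von Mises variable $\psi=\int_0^sb_1F=\int_0^zu$. We solve
\begin{equation}\label{eq:mises}
\del_x\bu=\del_\psi(u\,\del_\psi\bu),\qquad \bu|_{\psi=0}=\bW,\qquad \bu|_{x=0}=\bu_* .
\end{equation}
Because the profile is prepared, $u_*\del_\psi\bu_*$ equals $\bU-\bW$ near $\psi=0$, and equals $\bU-\bu_*$ for large $\psi$. The first property gives compatibility to all orders. Also $u_*\ge\min(U_1,W_1)/\Lambda$. So we can solve the first equation of \eqref{eq:mises} for $u$, and then the second, which is linear, for $v$.

Every affine function of $\bu$ solves the same linear equation and obeys the maximum principle. Apply this to the linear coordinates $\lambda$ and $\beta=\lambda e^{-s}$. The inequalities
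\[
\Lambda^{-1}\le\lambda\le\Lambda,\qquad |1-\lambda|\le\Lambda\beta
\]
persist, and $0<\beta<\lambda$ for $\psi>0$. The quotient $\eta=\beta/\lambda=e^{-s}$ solves
\[
\del_x\eta=\lambda^{-2}\del_\psi(u\lambda^2\del_\psi\eta).
\]
By Hopf's lemma $\del_\psi\eta<0$ at $\psi=0$, and the same is true at $x=0$. The function $\del_\psi\eta$ is a bounded solution of a linear parabolic equation with bounded coefficients. It is therefore negative everywhere.

For large $\psi$, the traveling wave $\bu_*(\psi-x)$ is an exact solution with $\lambda=\tau=1$. The difference $\mathbf d=\bu-\bu_*(\psi-x)$ vanishes at $x=0$ and satisfies
\[
\del_x\mathbf d=\del_\psi(u\,\del_\psi\mathbf d)+\del_\psi\big(d_1\,\del_\psi\bu_*(\psi-x)\big).
\]
Comparison with $C_ke^{C_kx-k\psi}$ shows that $d_1=O(e^{-k\psi})$ for every $k$. By interpolation its derivatives decay in the same way, and then the same argument applies to $d_2$. For the traveling wave, $\beta\ge ce^{-C\psi}$. So the perturbation is negligible compared with $\beta$. It follows that $s\to\infty$ as $\psi\to\infty$, and that $\lambda$ and $\tau=u\del_\psi s$ tend to $1$ with all derivatives.

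Finally put $z=\int_0^\psi u^{-1}$ and $w=u\,\del_xz$, with the derivative taken at fixed $\psi$. This turns \eqref{eq:mises} into a solution of \eqref{eq:prandtl} which is independent of $y$, and Lemma~\ref{lem:crocco} applies.
\end{proof}

The second lemma is a compactness form of velocity averaging, which goes back to Golse, Lions, Perthame, and Sentis \cite{glps} and, in $L^p$, to DiPerna, Lions, and Meyer \cite{dlm}. A right side containing a full derivative in the transport variables is treated by Perthame and Souganidis \cite{ps}. The case we need has a short proof by their method.

\begin{lemma}[Averaging Lemma]\label{lem:averaging}
Let $\Omega\subset\R^2\times(0,\infty)$ be open and let $1<p\le2$. Suppose that $f_n$ is bounded in $L^2_{\rm loc}(\Omega)$ and
\[
Tf_n=\sum_{i=0}^1\del_s^i\big(g_n^i+\nabla\cdot\mathbf r_n^i\big),
\]
where $g_n^i$ is bounded and $\mathbf r_n^i\to0$ in $L^p_{\rm loc}(\Omega)$. Then for every $\phi\in C_c^\infty(\Omega)$, the sequence $\int\phi f_n\,ds$ is precompact in $L^1(\R^2)$.
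\end{lemma}

\begin{proof}
The product $\phi f_n$ satisfies an equation of the same form. So we may assume that all functions are supported in a fixed compact set, and study $\int f_n\,ds$. Let $\xi$ be the Fourier variable dual to $(x,y)$, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Take $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
\[
\chi_\eps(\xi,s)=\chi\Big(\frac{\bb(s)\cdot\xi}{\eps\langle\xi\rangle}\Big),\qquad a_\eps(\xi,s)=\frac{1-\chi_\eps}{\mathrm i\,\bb(s)\cdot\xi}.
\]
After an integration by parts in $s$,
\[
\int\hat f_n\,ds=\int\chi_\eps\hat f_n\,ds+\sum_{i=0}^1(-1)^i\int\del_s^ia_\eps\,\big(\hat g_n^i+\mathrm i\,\xi\cdot\hat{\mathbf r}_n^i\big)\,ds .
\]
For fixed $\eps$, both $a_\eps$ and $\del_sa_\eps$ are symbols of order $-1$, uniformly in $s$. By Mikhlin's theorem, the sum is the transform of a bounded sequence in $W^{1,p}$ plus a null sequence in $L^p$. In the first term, the frequencies $|\xi|\le1$ give a bounded sequence in $H^1$. All these parts are precompact in $L^1_{\rm loc}$.

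The function $\bb(s)\cdot\xi$ is affine in $e^{-s}$, and $|\bU\cdot\xi|+|\bW\cdot\xi|\ge c|\xi|$ by \eqref{eq:UW}. Hence for $|\xi|\ge1$, the values of $s$ in a bounded interval for which $\chi_\eps\ne0$ have measure $O(\eps)$. By the Cauchy--Schwarz inequality and Plancherel's theorem, the remaining part is $O(\eps^{1/2})$ in $L^2$, uniformly in $n$. Letting $\eps\to0$ proves the lemma.
\end{proof}

\end{document}
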